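\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\WWW}{\mathcal{W}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sinai billiards with infinite horizon]{Equilibrium states for Sinai billiards with infinite horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for a Sinai billiard flow with infinite horizon, a H\"older potential has at most one ergodic equilibrium state besides those carried by straight-line orbits, and that this measure has positive entropy, full support, and the K property. In particular, every such flow has a unique measure of maximal entropy. We also show that the straight-line orbits can produce a first order phase transition.
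\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi=(\Phi_t)$ be a continuous flow on a compact metric space $\Omega$. The \emph{pressure} of a continuous potential $\ph\colon\Omega\to\RR$ is $P(\ph)=\sup_\mu(h_\mu(\Phi_1)+\int\ph\,d\mu)$, where $\mu$ ranges over invariant probability measures, and a measure attaining the supremum is an \emph{equilibrium state}. Two basic questions are whether there is only one equilibrium state, and whether all of them have positive entropy. The second property is equivalent to
\begin{equation}\label{eqn:hyp}
P(\ph)>\sup_\mu\int\ph\,d\mu,
\end{equation}
and potentials satisfying this inequality are called \emph{hyperbolic} \cite{IRRL12}.

For a transitive Anosov flow and a H\"older potential, both answers are positive \cite{BR75}. Buzzi \cite{Buz04} proved \eqref{eqn:hyp} for continuous transitive piecewise monotonic interval maps. Climenhaga and Cyr \cite{CC19} proved it for shift spaces in which a word of length $n$ can be prepared for gluing by changing $o(\log n)$ symbols. We study the two questions for the periodic Lorentz gas. Like the maps in Buzzi's theorem, this flow is continuous but folds the curves that it expands. When the horizon is infinite it also contains families of orbits with no expansion at all.

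A \emph{Sinai billiard table} $Q$ is obtained from the torus $\RR^2/\ZZ^2$ by removing the interiors of one or more (finitely many) disjoint closed convex discs, the \emph{scatterers}, whose boundaries are $C^3$ with positive curvature. The billiard flow acts on the space $\Omega$ obtained from $Q\times S^1$ by identifying each incoming vector with its reflection. A potential on $\Omega$ is \emph{H\"older} if it is H\"older on $Q\times S^1$. Let $Z\subset\Omega$ be the union of the \emph{straight-line orbits}, those that never hit a scatterer transversally. The horizon is \emph{infinite} if $Z\neq\emptyset$.

For finite horizon, Baladi and Demers \cite{BD20} constructed a unique measure of maximal entropy for the collision map under a sparse recurrence condition, which Climenhaga and Day \cite{CD26} have since removed. Under conditions of the same type, Carrand \cite{Car22} treated a class of H\"older potentials, and Baladi, Carrand, and Demers \cite{BCD24} obtained a unique measure of maximal entropy for the flow. For infinite horizon the picture is different: the collision map has infinite entropy and many measures that attain it \cite{Che91,CT96}, while the flow has finite entropy \cite{BFK98}. Demers and Liverani ask whether the flow has a unique measure of maximal entropy, and what its properties are \cite[Problem 8.5]{DL26}.

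We answer this question, and describe the equilibrium states of all H\"older potentials. The proof uses no hypothesis on the horizon, so none appears in the statement.

\begin{theorem}\label{thm:main}
Let $\ph$ be a H\"older potential for a Sinai billiard flow. Then $\ph$ has an equilibrium state, and at most one of its ergodic equilibrium states is not carried by $Z$. If there is such a measure, then it has positive entropy, is fully supported, and has the K property.
\end{theorem}

The orbits in $Z$ are closed, so the measures that they carry are explicit. Write $P_Z(\ph)$ for the largest average of $\ph$ over an orbit in $Z$, with $P_Z=-\infty$ if $Z=\emptyset$. These orbits are the only obstruction to \eqref{eqn:hyp}.

\begin{corollary}\label{cor:gap}
For a H\"older potential $\ph$, the following are equivalent.
\begin{enumerate}[label=\upshape{(\alph{*})}]
\item $\ph$ is hyperbolic.
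\item $P(\ph)>P_Z(\ph)$.
\item $\ph$ has a unique equilibrium state, and it has positive entropy.
\end{enumerate}
\end{corollary}
\begin{proof}
Clearly (a) implies (b). Under (b) no equilibrium state is carried by $Z$, so Theorem \ref{thm:main} and the ergodic decomposition give (c). If (a) fails, then a measure maximising $\int\ph\,d\mu$ is an equilibrium state with zero entropy, so (c) fails.
\end{proof}

\begin{corollary}\label{cor:mme}
Every Sinai billiard flow with infinite horizon has a unique measure of maximal entropy. It is fully supported and has the K property; in particular, it is mixing of all orders.
\end{corollary}
\begin{proof}
Liouville measure has positive entropy \cite{Sin70}, so $P(0)>0=P_Z(0)$.
\end{proof}

\begin{remark}
The set $Z$ plays the role of the singular set of a rank one geodesic flow. In that setting, the counterpart of Corollary \ref{cor:mme} is due to Knieper \cite{Kni98}, uniqueness under a pressure gap to Burns, Climenhaga, Fisher, and Thompson \cite{BCFT18}, and uniqueness among hyperbolic measures to Lima and Poletti \cite{LP25}. Those proofs use smoothness of the flow. For billiards, a measure of positive entropy can be so concentrated near tangencies that Pesin theory does not apply to it \cite{CDLZ24}. We use smooth ergodic theory only for Liouville measure.
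\end{remark}

Both alternatives in Theorem \ref{thm:main} occur, even for the same potential. A \emph{corridor} is a maximal open strip in the plane that meets no lift of a scatterer. It is filled by closed orbits from $Z$, running in either of two directions.

\begin{theorem}\label{thm:corridor}
Suppose that the table has a corridor.
\begin{enumerate}[label=\upshape{(\roman{*})}]
\item Let $\ph$ have modulus of continuity $o(\delta\log(1/\delta))$; for example, let $\ph$ be Lipschitz. If all the orbits running in one direction along some corridor have average $P_Z(\ph)$, then $\ph$ is hyperbolic.
\item There are a smooth potential $\ph$ and $t_0\in(0,\infty)$ with the following properties. For $0\le t<t_0$, the potential $t\ph$ is hyperbolic. For $t>t_0$, all its equilibrium states are carried by $Z$. For $t=t_0$ it has ergodic equilibrium states both on and off $Z$, and $t\mapsto P(t\ph)$ is not differentiable at $t_0$.
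\end{enumerate}
\end{theorem}

\begin{remark}
Each part of Theorem \ref{thm:main} after existence is proved by showing that its failure would create extra pressure. We find orbit segments that can be glued at bounded cost, and gain entropy from the choice of where to cut them. This is the mechanism of \cite[Theorem 6.1]{CFT19} and \cite{CC19}, and the modulus in Theorem \ref{thm:corridor}(i) corresponds to the sublogarithmic threshold in \cite{CC19}. The main work is the gluing. For measures of positive entropy we trap curves between two stable leaves, in the spirit of Buzzi's hyperbolic strips \cite{Buz09}. For measures of zero entropy, smooth leaves may be missing, and we replace them by folded continua, as in the theory of continuum-wise expansive maps \cite{Kat93}.
\end{remark}

\begin{remark}
We do not prove the Bernoulli property or any rate of mixing. Problem 8.5 of \cite{DL26} also asks about the potentials $-t\tau$ for the collision map, where $\tau$ is the flight time, and we do not treat that family.
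\end{remark}

\section{Background definitions}

\subsection{The flow and the collision map}

The letter $C$ denotes constants that may change from line to line. Write $q_t(x)$ for the position of $\Phi_tx$, and use on $\Omega$ the metric
\[
d(x,y)=\max_{|t|\le1}\operatorname{dist}(q_t(x),q_t(y)),
\]
which induces the quotient topology. Let $B_t(x,\eps)$ be the set of $y$ with $d(\Phi_sx,\Phi_sy)\le\eps$ for all $s\in[0,t]$. Let $\tau_0\in(0,1)$ be the least distance between scatterers in the plane. If $\ph$ is $\alpha$-H\"older, then
\begin{equation}\label{eqn:holder}
\int_0^1|\ph(\Phi_tx)-\ph(\Phi_ty)|\,dt\le Cd(x,y)^{\alpha/2}.
\end{equation}
Indeed, if $\delta=d(x,y)$ is small, then the velocities at time $t$ differ by at most $2\sqrt\delta$ unless one of the orbits has a collision during $[t-\sqrt\delta,t]$.

A straight line in the torus is closed or dense. Hence $Z$ is a compact set of closed orbits, and every other orbit has infinitely many transversal collisions in both time directions.

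Let $M=\partial Q\times[-\pi/2,\pi/2]$ be the set of outgoing vectors, with the coordinates of \cite{CM06}: $r$ is arclength, and $\theta$ is the angle from the normal towards increasing $r$. We picture $r$ as horizontal. Let $T\colon M\to M$ be the collision map (tangencies count as collisions), $\tau$ the flight time, and $S_nf=\sum_{k<n}f\circ T^k$. An orbit is \emph{regular} if it has no tangency; \emph{future-regular} and \emph{past-regular} points of $M$ have none at times $\ge0$ and $\le0$, respectively. The map $(r,\theta)\mapsto(r,-\theta)$ conjugates $T$ to $T^{-1}$, so every statement below has a time-reversed version, which we use freely.

We lift orbits to the universal cover $\tilde Q$ of $Q$, always giving nearby points nearby lifts. The boundary components of $\tilde Q$ are called \emph{walls}; on each wall $r$ is a real coordinate. The \emph{itinerary} of an orbit segment is the list of walls that it hits transversally. Two points of $M$ are \emph{matched on $[m,n]$} if they have lifts whose $k$th collisions are transversal and lie on a common wall for every $m\le k\le n$. We always compare matched points in these lifts.

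A pair of points is \emph{increasing} if $\Delta r\,\Delta\theta\ge0$, and \emph{decreasing} if $\Delta r\,\Delta\theta\le0$. A vertical pair is both. There are constants $0<k_0<k_1$ and $\Lambda>1$ for which the following two facts hold \cite[\S2.11 and Chapter 4]{CM06}. Here a \emph{u-arc} is a graph over a nondegenerate compact $r$-interval with all difference quotients in $[k_0,k_1]$, and an \emph{s-arc} is one with difference quotients in $[-k_1,-k_0]$.
\begin{enumerate}[label=(B\arabic{*})]
\item\label{cones} Along transversal collisions, $T$ is a local diffeomorphism and all entries of $DT$ are negative. If $v=(dr,d\theta)\ne0$ has $dr\,d\theta\ge0$, then $DTv$ has slope in $[k_0,k_1]$, and $\|DT^nv\|\ge C^{-1}\Lambda^n\|v\|$.
\item\label{sing} The interior points of $M$ that are not future-regular form a countable union of s-arcs.
\end{enumerate}

\subsection{Matched orbits and leaves}

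\begin{lemma}\label{lem:order}
Let $x,y$ be matched on $[0,1]$. Then their base points are less than one turn around the scatterer apart. If $x\le z\le y$ in both coordinates, then $z$ is matched with them on $[0,1]$, and $Ty\le Tz\le Tx$.
\end{lemma}
\begin{proof}
Two straight rays in $\tilde Q$ that leave a wall at different points and then meet bound a flat triangle with one concave side. By Gauss--Bonnet, its angles and the total curvature of that side add up to $\pi$. Two disjoint flights between the same walls bound a quadrilateral, for which the corresponding sum is $2\pi$. This proves the first claim. It also shows that the rays of an increasing pair of distinct points do not meet after time $0$, since the two base angles would add up to at least $\pi$.

So if $x\le z\le y$ are distinct, then the flights of $x$ and $y$, together with arcs of the two walls, bound a compact disc, and the ray of $z$ can leave this disc only by hitting a wall transversally. By strict convexity, a straight segment meets each wall at most once. Hence the first collision of $z$ is transversal and on the second wall. The last claim follows from \ref{cones}.
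\end{proof}

Let $x,y$ be matched on $[0,n]$ with $n\ge1$, and put $\delta_k=|T^kx-T^ky|$; these distances are bounded by Lemma \ref{lem:order}. If the pair is increasing at time $k$, then the segment joining it stays matched until time $n$, and its images are monotone curves. With \ref{cones} and time reversal this gives
\begin{equation}\label{eqn:contract}
\begin{aligned}
\text{increasing at time }k&\ \Longrightarrow\ \text{increasing afterwards, and }\delta_k\le C\Lambda^{k-n}\delta_n,\\
\text{decreasing at time }k&\ \Longrightarrow\ \text{decreasing before, and }\delta_k\le C\Lambda^{-k}\delta_0.
\end{aligned}
\end{equation}
In particular $\delta_k\le C\Lambda^{-\min(k,n-k)}$. The $k$th flights differ in length, position, and velocity by at most $C(\delta_k+\delta_{k+1})$, so
\begin{equation}\label{eqn:time}
|S_n\tau(x)-S_n\tau(y)|\le C(\delta_0+\delta_n).
\end{equation}
Note also that $T^n$ maps a u-arc whose points are matched on $[0,n]$ to a u-arc.

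The \emph{stable leaf} $W^s(x)$ of a future-regular point is the set of points matched with $x$ on $[0,\infty)$. It is a graph over an interval, possibly a single point, with difference quotients in $[-k_1,-k_0]$. Indeed, by \eqref{eqn:contract} any two of its points $x,y$ are decreasing at all times, which gives the slopes. If $R_n$ is the rectangle spanned by $T^nx$ and $T^ny$, then by Lemma \ref{lem:order} the sets $T^{-n}R_n$ are nested, and their intersection is a connected subset of $W^s(x)$ containing $x$ and $y$. Let $r^s(x)$ be the largest $a$ for which $W^s(x)$ projects over $(r(x)-a,r(x)+a)$. Define $W^u$ and $r^u$ by time reversal. Orbits on the same stable leaf converge to each other after a shift of time.

These leaves are the usual maximal stable and unstable manifolds. Let $\nu_0$ be the normalisation of $\cos\theta\,dr\,d\theta$. We use three classical results of Sinai's theory \cite{Sin70,CM06}, which hold for finite and infinite horizon.
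\begin{enumerate}[label=(B\arabic{*}),start=3]
\item\label{mixing} $(T,\nu_0)$ is ergodic, and the flow is mixing for Liouville measure \cite[Chapter 6]{CM06}.
\item\label{ac} The conditional measures of $\nu_0$ on unstable leaves are equivalent to length \cite[Chapter 5]{CM06}.
\item\label{fund} If $z$ is future-regular and $A>0$, then the $\nu_0$-proportion of points $y\in B(z,\rho)$ with $r^s(y)>A\rho$ tends to $1$ as $\rho\to0$.
\end{enumerate}
The last is Sinai's fundamental theorem \cite[Theorem 5.70]{CM06}, integrated over a family of parallel unstable segments.

\subsection{Complexity}

The next two lemmas give a version, in flow time, of Bunimovich's linear bound on complexity \cite{BSC90}.

\begin{lemma}\label{lem:double}
Given scatterers $B_0,\dots,B_m$ in the plane, only finitely many trajectories start tangent to $B_0$, have their transversal collisions at $B_1,\dots,B_{m-1}$ in this order, and end tangent to $B_m$.
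\end{lemma}
\begin{proof}
By compactness, it suffices to show that two such trajectories coincide if their initial vectors are close and their final vectors are close. Let $q_k,q_k'$ be the collision points and $v_k,v_k'$ the outgoing velocities, and follow the quantity $J=(q-q')\cdot(v-v')$. At a collision each velocity changes by a positive multiple of the normal, so by convexity $J$ does not decrease. Over the $k$th flights, of lengths $l,l'$, it increases by $\frac12(l+l')|v_k-v_k'|^2\ge\tau_0|v_k-v_k'|^2$. At either end, the chord $q-q'$ is parallel to a tangent lying between $v$ and $v'$, so $|J|\le\frac12|q-q'||v-v'|^2$. If $|q-q'|<\tau_0$ at both ends, these inequalities force $v_0=v_0'$, and then $q_0=q_0'$.
\end{proof}

\begin{lemma}\label{lem:complexity}
For every $\eta>0$ there are $\eps>0$ and $C$ such that for all $x$ and $t$, the points of $B_t(x,\eps)$ have at most $Ce^{\eta t}$ itineraries during $[-1,t+1]$.
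\end{lemma}
\begin{proof}
Fix $L\ge1$, a point $x$, and an interval slightly larger than $[-1,L+1]$ whose endpoints are not collision times of $x$. In this interval $x$ has $k\le CL$ tangencies. The itinerary of a nearby orbit is determined by whether it hits, touches, or misses the scatterer at each of them.

Take a small disc through $x$ transversal to the flow. Holonomy along the flow is a local homeomorphism, so the orbits that touch at the $j$th tangency form an arc through the centre of the disc. By Lemma \ref{lem:double}, any two of these arcs meet in a finite set. Near the centre they therefore form a star with $2k$ legs, and the itinerary is constant on each leg and on each sector between legs. This gives at most $4k+1$ itineraries.

Allowing for collisions near the endpoints, a neighbourhood of $x$ has at most $CL$ itineraries during any given subinterval of $[-1,L+1]$, with $C$ independent of $x$ and $L$. Let $2\eps$ be less than a Lebesgue number of the cover by these neighbourhoods. Cutting $[-1,t+1]$ into blocks gives the bound $(CL)^{t/L+1}$. Now take $L$ large.
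\end{proof}

\subsection{Symbols and conditional measures}\label{sec:symbols}

The \emph{symbol} of $x\in M$ is the triple of walls at its collisions $-1,0,1$, when these are transversal, taken modulo deck transformations. Write $x_k$ for the symbol of $T^kx$, and $[w]$ for the set of points whose symbols from time $0$ on begin with the word $w$. By Lemma \ref{lem:order}, no nontrivial deck transformation preserves both walls of a flight. So two points have the same symbols at the times $m<k<n$ exactly when they are matched on $[m,n]$. Thus the symbols separate regular points, and the past $(x_k)_{k<0}$ determines, and is determined by, the leaf $W^u(x)$. For a $T$-invariant measure $\nu$ on regular points, write $\nu^u_x$ for its conditional measure given the past.

Let $\mu$ be an ergodic flow-invariant measure with positive entropy. Then $\mu(Z)=0$. Moreover, almost every orbit is regular: otherwise almost every orbit would have two tangencies, by recurrence, and there are only countably many such orbits by Lemma \ref{lem:double}. So $\mu$ is the suspension of an ergodic $T$-invariant probability measure $\nu$ on regular points, with $\int\tau\,d\nu<\infty$ and $h_\nu(T)=h_\mu(\Phi_1)\int\tau\,d\nu$.

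Balls in $\tilde Q$ meet at most exponentially many walls, so integrability of $\tau$ implies that the partition into symbols has finite entropy. Putting $g(x)=\nu^u_x[x_0]$, we get
\begin{equation}\label{eqn:g}
h_\nu(T)=-\int\log g\,d\nu,\qquad \nu^u_x[x_0\cdots x_{n-1}]=e^{S_n\log g(x)}.
\end{equation}
Since $h_\nu(T)>0$, the measures $\nu^u_x$ have no atoms, so for almost every $x$ the measure $\nu_x^u$ charges both sides of $x$ in $W^u(x)$. By time reversal, $r^s>0$ almost everywhere.

We will use Atkinson's theorem \cite{Atk76}: if a map preserves a probability measure, $f$ is integrable, and $S_nf/n\to0$ almost everywhere, then for any measurable set $G$, almost every $x\in G$ returns to $G$ at infinitely many times $n$ with $|S_nf(x)|<1$.

Finally, a \emph{continuum} is a nonempty compact connected set; it is \emph{nontrivial} if it is not a point. We use the following standard facts \cite{Nad92}. The subcontinua of a compact metric space form a compact space in the Hausdorff metric. If a continuum $Y$ is not contained in a closed set $D$, then every component of $Y\cap D$ meets $\partial D$. If a continuous function maps $Y$ over a compact interval, then it maps some subcontinuum of $Y$ onto that interval.

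\section{Proof of Theorem \ref{thm:main}}

We prove existence in \S\ref{sec:prelim} and develop the gluing tools in \S\ref{sec:connect}. These give positive entropy in \S\ref{sec:positive}, uniqueness in \S\ref{sec:unique}, and the remaining properties in \S\ref{sec:complete}.

\subsection{Preliminaries for the proof}\label{sec:prelim}

\begin{lemma}\label{lem:usc}
The function $\mu\mapsto h_\mu(\Phi_1)$ is bounded and upper semicontinuous. In particular, every continuous potential has an equilibrium state.
\end{lemma}
\begin{proof}
Given $\eta$, take $\eps$ from Lemma \ref{lem:complexity}. Given $\delta>0$, take $m$ with $\Lambda^{-m}<\delta$. Consider two regular points of $B_t(x,\eps)$ with the same itinerary during $[-1,t+1]$. Suppose that their positions at the times $-1$ and $t+1$, and the places and times of their first $m$ and last $m$ collisions, agree to within $\delta$. By \eqref{eqn:contract} and \eqref{eqn:time}, all their corresponding collisions are then $C\delta$-close in place and time, so the orbits are $C\delta$-close throughout $[0,t]$.

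Regular points are dense, so $B_t(x,\eps/2)$ is covered by $C_\delta(1+t)^{2m}e^{\eta t}$ sets of the form $B_t(y,C\delta)$. Thus $\Phi_1$ is asymptotically entropy expansive, and the lemma follows from \cite{Mis76}.
\end{proof}

From now on $\ph$ is $\alpha$-H\"older, and we subtract a constant so that $P(\ph)=0$. The \emph{weight} of an orbit segment $(y,t)$ is $\exp\int_0^t\ph(\Phi_sy)\,ds$. All our contradictions come from the next lemma.

\begin{lemma}\label{lem:count}
Fix $\eps,L>0$. Let $E_k$ be a finite set of orbit segments of length at most $Lk$. Suppose that any two of them either are more than $\eps$ apart at some time belonging to both, or have different itineraries. Then the total weight of $E_k$ is $e^{o(k)}$ or smaller.
\end{lemma}
\begin{proof}
Fix $\eta>0$, and consider the segments in $E_k$ with length in $[n,n+1)$. If $\eps'$ is small, then those that start in a given ball $B_n(y,\eps')$ have pairwise different itineraries, so by Lemma \ref{lem:complexity} there are at most $Ce^{\eta n}$ of them. Repeatedly select a heaviest remaining segment and discard those in its ball. This yields an $(n,\eps')$-separated set that keeps a proportion $C^{-1}e^{-\eta n}$ of the weight. Since $P(\ph)=0$, the variational principle bounds the weight of such a set by $Ce^{\eta n}$. Sum over $n\le Lk$ and let $\eta\to0$.
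\end{proof}

\subsection{Connecting orbits}\label{sec:connect}

Let $W$ be a leaf that projects over a compact interval $I$. A continuum \emph{crosses $W$ over $I$ with margin $b$} if it has a subcontinuum lying over $I$ that contains a point at least $b$ above $W$ and a point at least $b$ below $W$. The following substitute for the Markov property needs no control on how fast orbits approach tangencies.

\begin{proposition}\label{prop:transfer}
Let $\nu$ be a $T$-invariant probability measure on regular points, $I$ a compact interval, and $a,b>0$. Let $F,F'$ be sets of positive measure such that
\begin{itemize}
\item for $x\in F$, we have $r(x)\in I$ and $W^s(x)$ projects over $I$;
\item for $x\in F'$, the measure $\nu^u_x$ charges both $\{r>r(x)+2a\}$ and $\{r<r(x)-2a\}$.
\end{itemize}
Then there are $n_0$ and subsets $G\subset F$, $G'\subset F'$ of positive measure, with $G=G'$ if $F=F'$, that have the following property. Suppose $x\in G$, $n\ge n_0$, and $x'=T^nx\in G'$. Then every continuum that crosses $W^s(x)$ over $I$ with margin $b$ has a subcontinuum $Y$ such that
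\begin{enumerate}[label=\upshape{(\alph{*})}]
\item $Y$ is matched with $x$ on $[0,n]$, lies over $I$, and is within vertical distance $b$ of $W^s(x)$;
\item $T^nY$ projects onto $[r(x')-a,r(x')+a]$ and is within vertical distance $b$ of $W^u(x')$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $\eta>0$ and $G'\subset F'$ of positive measure on which both masses in the hypothesis exceed $\eta$. By martingale convergence, the conditional probability of $F$ given $(x_k)_{k<n}$ tends to $1$ almost everywhere on $F$. By Egorov's theorem it exceeds $1-\eta$ for all $n\ge n_0$ on a subset $G\subset F$ of nearly full measure. If $F=F'$, replace both sets by their intersection.

After discarding a null set, the conditional measure at $x$ given $(x_k)_{k<n}$ is the pullback of $\nu^u_{x'}$ by $T^n$. Hence there are $x^\pm\in F$ with
\[
T^nx^\pm\in W^u(x'),\qquad \pm\bigl(r(T^nx^\pm)-r(x')\bigr)>2a.
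\]
The leaves $W^s(x^\pm)$ are disjoint and matched with $x$ on $[0,n]$. Let $D$ be the closed region between them over $I$. Lemma \ref{lem:order}, applied to vertical segments, shows that all of $D$ is matched with $x$ on $[0,n]$. By \eqref{eqn:contract}, $D$ is within vertical distance $C\Lambda^{-n}$ of $W^s(x)$.

So if $n_0$ is large, the given continuum has a subcontinuum in $D$ that meets both leaves $W^s(x^\pm)$. Its image under $T^n$ contains points within $C\Lambda^{-n}$ of $T^nx^+$ and of $T^nx^-$, so it has a subcontinuum $T^nY$ projecting onto $[r(x')-a,r(x')+a]$. Each point of $T^nY$ forms a vertical pair with a point of $W^u(x')$, and this pair is matched on $[-n,0]$. By \eqref{eqn:contract} its length is at most $C\Lambda^{-n}<b$.
\end{proof}

Put $\beta=k_0/(10+10k_1)$. A leaf through a point within $\beta\rho$ of $z$ has height within $k_0\rho/10$ of $\theta(z)$ above $r(z)$, provided that it extends that far.

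\begin{lemma}\label{lem:cross}
Let $U_j\to U$ be continua in the interior of $M$, with $U$ nontrivial. Suppose that $U$ is a u-arc, or that it meets $W^u(y)$ only for a $\nu_0$-null set of $y$. Then for every small $\rho$ there are an interval $I$ of length $2\rho$, a set $F$ with $\nu_0(F)>0$, and a subsequence such that for all $y\in F$:
$r(y)\in I$, $r^s(y)>5\rho$, and each $U_j$ crosses $W^s(y)$ over $I$ with margin $k_0\rho/4$.
\end{lemma}
\begin{proof}
We first find a future-regular $z\in U$ such that, for all small $\rho$, there are two \emph{barriers}. These are u-arcs over $I=[r(z)-\rho,r(z)+\rho]$, disjoint from $U$, one passing above $z$ and one below, each at vertical distance less than $k_0\rho$ from $z$.

If $U$ is a u-arc, then by \ref{sing} all but countably many of its points are future-regular. Take an interior one, and use vertical translates of $U$ as barriers. Otherwise, suppose first that $U$ contains a regular point $z$. By \ref{fund}, near each of $z\pm(0,k_0\rho/2)$ there is a point whose unstable leaf projects over $I$ and misses $U$. Use these leaves.

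Now suppose that $U$ has no regular point. By \ref{sing} and Baire's theorem, a relatively open subset of $U$ lies in a single u-arc or s-arc, and it contains a subarc. An s-arc is impossible: near a past-regular interior point it would meet a positive measure set of unstable leaves, by \ref{fund}. In the case of a u-arc we argue as in the first case.

For large $j$ the continuum $U_j$ misses the barriers and contains a point $z_j\to z$, and for small $\rho$ it does not lie in the region between the barriers. So a subcontinuum of $U_j$ in this region joins $z_j$ to one of the two vertical sides. Along a subsequence it is always the same side, say the right; the other case is symmetric. The point reached lies above the lower barrier, so its height is at least $\theta(z)$. Let $F$ consist of the points within $\beta\rho$ of $z+(\rho/2,0)$ with $r^s>5\rho$. It has positive measure by \ref{fund}. The stable leaves of these points pass at least $k_0\rho/4$ above $z_j$, and at least $k_0\rho/4$ below the point reached.
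\end{proof}

\begin{proposition}\label{prop:continua}
Let $\UUU,\SSS$ be compact families of nontrivial continua in $\Omega$. Suppose that $\diam\Phi_{-t}U\to0$ and $\diam\Phi_tS\to0$ as $t\to\infty$, for all $U\in\UUU$ and $S\in\SSS$. Then there is $L_0$ such that for all $U\in\UUU$ and $S\in\SSS$, we have $\Phi_tU\cap S\ne\emptyset$ for some $t\in[1,L_0]$.
\end{proposition}
\begin{proof}
Suppose that $(U_j,S_j)\to(U,S)$ and that there is no such $t\in[1,j]$ for the $j$th pair. Distinct periodic points are not asymptotic, so $U$ contains a point $x\notin Z$. This point has a transversal collision at some time greater than $2$. Take subcontinua of $U_j$ of a fixed small size through points tending to $x$, and flow them to that collision. Along a subsequence we get continua $U_j'\to U'$ in the interior of $M$. Distinct points on a short orbit segment are not asymptotic, so $U'$ is nontrivial.

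If $W^u(y)$ meets $U'$, then $y$ is backward asymptotic to a time shift of $x$. Such points form a null set. Indeed, if the shift is at most $l$, then for every $\delta>0$ and all large $t$, the position $q_{-t}(y)$ lies within $\delta$ of the path traced by $x$ during $[-t-l,-t+l]$. For each $t$, this condition has Liouville measure at most $Cl\delta$.

So Lemma \ref{lem:cross} gives $I$ and $F$ for the continua $U_j'$. Flowing the $S_j$ backwards, we get in the same way continua $S_j'$ that cross $W^u(y)$ for all $y$ in a set $F'$ of positive measure, over an interval $I'\ni r(y)$ of length $2\rho'$, where $r^u(y)>5\rho'$. By \ref{ac}, Proposition \ref{prop:transfer} applies to $\nu_0$ with $a=2\rho'$ and with $b$ less than both margins. By ergodicity there are $x\in G$ and $n\ge n_0$ with $T^nx\in G'$.

Each $U_j'$ then has a subcontinuum whose image under $T^n$ runs across the strip over $I'$ within distance $b$ of $W^u(T^nx)$. This image meets $S_j'$, which joins points above it to points below it inside the strip. By \eqref{eqn:time}, the resulting orbits from $U_j$ to $S_j$ have bounded length, a contradiction.
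\end{proof}

A \emph{$(z,\rho)$-arc} is a u-arc over $[r(z)-\rho,r(z)+\rho]$ whose height above $r(z)$ is within $k_0\rho/5$ of $\theta(z)$. These arcs form a compact family.

\begin{proposition}\label{prop:arcs}
Let $z$ be regular and let $\rho$ be small enough, depending on $z$. Given $m\in\NN$ and a compact family of u-arcs in the interior of $M$, there is $L_0$ with the following property. Each arc in the family has a subarc $W'$, matched on $[0,n]$ for some $n\ge m$, such that $T^nW'$ is a $(z,\rho)$-arc and $S_n\tau\le L_0$ on $W'$.

Given $\omega>0$, we can also require that $S_n\tau$ be within $C\rho$ of an odd multiple of $\pi/\omega$ on $W'$, where $C$ depends only on the table.
\end{proposition}
\begin{proof}
Otherwise there is a convergent sequence of arcs $W_j$ for which the claim fails with $L_0=j$. Lemma \ref{lem:cross} gives $I$ and $F$, with $|I|\le\rho$. Let $F'$ be the set of points within $\beta\rho$ of $z$ with $r^u>5\rho$, which has positive measure by \ref{fund}. Apply Proposition \ref{prop:transfer} to $\nu_0$, with $a=2\rho$ and with $b\le k_0\rho/10$ less than the margin.

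Shrink $G$ so that $S_{m+n_0}\tau$ is bounded on it. Since the flow is mixing, for every large $t$ there are $x\in G$ and $n$ with $T^nx\in G'$ and $|S_n\tau(x)-t|\le\rho$; then $n\ge m+n_0$. Fix such a $t$, an odd multiple of $\pi/\omega$ if $\omega$ is given. Each $W_j$ has a subarc matched with $x$ on $[0,n]$ whose image is a $(z,\rho)$-arc. By \eqref{eqn:time}, $|S_n\tau-t|\le C\rho$ on this subarc, a contradiction.
\end{proof}

\subsection{Positive entropy}\label{sec:positive}

A collision is \emph{$\chi$-steep} if $\cos\theta\ge\chi$. By compactness, for each $\chi\in(0,1)$ there is $\eps_\chi>0$ such that if $x$ is a $\chi$-steep collision and $d(x,y)\le\eps_\chi$, then $y$ has exactly one collision within time $\tau_0/3$. This collision is $\chi/2$-steep, lies on the same wall, and depends continuously on $y$.

Say that $x$ has a \emph{$(\chi,\kappa,K)$-good future} if for every $j\ge1$, its $j$th $\chi$-steep collision after time $0$ occurs by time $\kappa j+K$. Define good pasts in the same way. The stable leaf of such a point may be trivial, but a folded version of it is not.

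\begin{lemma}\label{lem:folded}
Given $\chi,\kappa,K$, there are $c,C,\eps_0>0$ such that for every $\eps\in(0,\eps_0]$, each point $x$ with a $(\chi,\kappa,K)$-good future lies in a continuum $S\subset\Omega$ with
\begin{equation}\label{eqn:folded}
\max_{t\ge0}\diam\Phi_tS=\eps,\qquad \diam\Phi_tS\le Ce^{-ct}\quad\text{for all }t\ge0.
\end{equation}
\end{lemma}
\begin{proof}
Fix $\eta$ with $8\eta\kappa<\log\Lambda$, and take $\eps_0\le\eps_\chi$ small enough for Lemma \ref{lem:complexity}. Let $t_1<t_2<\cdots$ be the times of the $\chi$-steep collisions of $x$, and fix a large $n$. The points that collide at time $t_n$ at the same place as $x$ form an arc, which $\Phi_{t_n}$ maps to a vertical segment of $M$. If $\eps_0$ is small, then by continuity there is a subarc $\Gamma\ni x$ with
\[
\max_{0\le t\le t_n}\diam\Phi_t\Gamma=\eps.
\]
Each $y\in\Gamma$ has a collision at a time $s_j(y)$ near $t_j$, for $1\le j\le n$. The functions $s_j$ are continuous, and $s_n\equiv t_n$.

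Fix $2\le j\le n$ and put $m=\min(2j,n)$. By \ref{sing}, the points of $\Gamma$ with no tangency before time $t_n$ are dense in $\Gamma$. Sort them into classes by their itinerary during $[-1,t_m+1]$, and by the positions in this list of the collisions $s_1,s_{j-1},s_j,s_{j+1},s_m$ (omit $s_{j+1}$ if $j=n$). The number of classes is at most $Cj^5e^{\eta t_m}\le C\Lambda^{j/4}$. Since $\Gamma$ is connected, the oscillation of a continuous function on $\Gamma$ is at most the sum of its oscillations on the classes.

Two points of one class are matched from collision $s_1$ to collision $s_m$. Each collision from $s_{j-1}$ to $s_{j+1}$ has at least $j-2$ of these matched collisions before it. If $m=2j$, it has at least $j-1$ after it. If $m=n$, the pair is vertical at the end, and so is decreasing throughout. In both cases, \eqref{eqn:contract} bounds the sum of the distances at the collisions from $s_{j-1}$ to $s_{j+1}$ by $C\Lambda^{-j}$.

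Hence $s_j-s_{j-1}$ has oscillation at most $C\Lambda^{-j}$ on each class, and at most $C\Lambda^{-3j/4}$ on $\Gamma$. Summing down from $n$, we find that $s_j$ has oscillation at most $C\Lambda^{-3j/4}$ on $\Gamma$.

Now let $t\le t_n$ be a time whose nearest steep collision time is $t_j$, so that $t$ lies between the collisions $s_{j-1}$ and $s_{j+1}$ of every point. The positions $q_t$ differ by at most $C\Lambda^{-3j/4}$ within a class, and so by at most $C\Lambda^{-j/2}$ on $\Gamma$. Since $t\le\kappa(j+1)+K$, we obtain
\[
\diam\Phi_t\Gamma\le Ce^{-ct}\quad\text{for }0\le t\le t_n-1,\qquad c=\frac{\log\Lambda}{2\kappa}.
\]
By uniform continuity, the diameter on $[t_n-1,t_n]$ tends to $0$ as $n\to\infty$. So the maximum $\eps$ is attained at a time bounded independently of $n$, and any limit $S$ of the arcs $\Gamma$ satisfies \eqref{eqn:folded}.
\end{proof}

The continua satisfying \eqref{eqn:folded} are nontrivial and form a compact family. This leads to a non-uniform specification property with summable errors.

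\begin{proposition}\label{prop:spec}
Given $\chi,\kappa,K$ and $\eps>0$, there are $c,L_0,L_1>0$ with the following property. Let $(x^i,t_i)$, $1\le i\le k$, be orbit segments with $t_i\ge L_1$, such that $x^i$ has a $(\chi,\kappa,K)$-good future and $\Phi_{t_i}x^i$ has a $(\chi,\kappa,K)$-good past. Then there are $y\in\Omega$ and times $s_i$, with $s_1=0$ and $s_{i+1}-s_i-t_i\in[1,L_0]$, such that
\begin{equation}\label{eqn:shadow}
d(\Phi_{s_i+t}y,\Phi_tx^i)\le\eps e^{-c\min(t,\,t_i-t)}\quad\text{for }0\le t\le t_i.
\end{equation}
The time $s_i$ depends only on $x^i$ and the earlier segments.
\end{proposition}
\begin{proof}
We may assume that $\eps\le\eps_\chi$. Put $K'=K+\kappa+1$. Apply Lemma \ref{lem:folded} and its time reversal, with parameters $(\chi/2,2\kappa,K')$ and a size $\eps'$ to be chosen, to get compact families $\SSS$ and $\UUU$. Let $L_0$ be given by Proposition \ref{prop:continua}, and put $L_1=L_0+4\kappa+2K+2$.

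Start with $y^1=x^1$. Suppose that $y^i$ has been built, and that with $e_i=s_i+t_i$ the point $\Phi_{e_i}y^i$ has a $(\chi/2,2\kappa,K')$-good past. Choose $U\in\UUU$ containing this point and $S\in\SSS$ containing $x^{i+1}$. Then choose $y^{i+1}$ and $s_{i+1}\in e_i+[1,L_0]$ with
\[
\Phi_{e_i}y^{i+1}\in U,\qquad \Phi_{s_{i+1}}y^{i+1}\in S.
\]
Put $\sigma(t)=\min(\eps',Ce^{-c_0t})\le\sqrt{C\eps'}\,e^{-c_0t/2}$, with $C$ and $c_0$ from the lemma. The times $e_i$ are at least $1$ apart, so for $l\ge i$ and $0\le t\le t_i$,
\[
d(\Phi_{s_i+t}y^l,\Phi_tx^i)\le\sigma(t)+\sum_{p\ge0}\sigma(t_i-t+p).
\]
For small $\eps'$ this gives \eqref{eqn:shadow} with $c=c_0/2$. For $i=1$ the first term is absent, and the distance is at most $\eps$ for all $t\le t_1$.

It remains to check that the new endpoint has a good past. Going back from the end of the $i$th segment, the shadowing orbit makes $j$ collisions that are $\chi/2$-steep within time $\kappa j+K'$, as long as this time is at most $t_i$ (and for every $j$ if $i=1$). Since $t_i\ge L_1$, it makes at least $(t_i+L_0)/2\kappa$ of them during the segment. So each complete segment, with the gap before it, takes time at most $2\kappa$ per collision counted. The $j$th collision before the endpoint therefore occurs within time $2\kappa j+K'$.
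\end{proof}

\begin{proposition}\label{prop:positive}
Every ergodic equilibrium state with $\mu(Z)=0$ has positive entropy.
\end{proposition}
\begin{proof}
We need two distinct periodic orbits $O_1,O_2$ that hit the scatterers perpendicularly. Consider the segments in the plane that join two scatterers perpendicularly and meet no other. They connect all the scatterers, because for any division of the scatterers into two classes, a shortest segment between the classes is of this kind. A connected $\ZZ^2$-periodic graph has at least two orbits of edges, and these give $O_1$ and $O_2$. Fix $\eps>0$ less than one sixth of the distance between them.

Suppose that $\mu$ has zero entropy, so that $\int\ph\,d\mu=0$. By the ergodic theorem, there are $\chi,\kappa,K$ such that the set $G$ of points with $(\chi,\kappa,K)$-good past and future has positive measure and contains $O_1\cup O_2$. Take $L_0,L_1$ from Proposition \ref{prop:spec}. By Atkinson's theorem there is $x\in G$ such that for any $R$, we can find times $L_1\le t_1<\dots<t_R$ with
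\[
t_{i+1}\ge t_i+L_0,\qquad \Phi_{t_i}x\in G,\qquad \int_0^{t_i}\ph(\Phi_sx)\,ds\ge-1.
\]
For each $i$, choose one of $O_1,O_2$ at distance more than $3\eps$ from $\Phi_{t_i+L_0}x$. The $i$th \emph{block} consists of the segment $(x,t_i)$ followed by a segment of that periodic orbit of length $L_1$.

Glue each of the $R^k$ sequences of $k$ blocks. By \eqref{eqn:holder} and \eqref{eqn:shadow}, each resulting segment has weight at least $e^{-Ck}$, with $C$ independent of $R$. Suppose that two sequences first differ at a place where one has block $i$ and the other has block $j>i$. These blocks start at the same time $s$. At time $s+t_i+L_0$, the first orbit is within $\eps$ of the periodic orbit chosen for $i$, and the second is within $\eps$ of $\Phi_{t_i+L_0}x$. So the two are more than $\eps$ apart. For $R>e^C$ this contradicts Lemma \ref{lem:count}.
\end{proof}

\subsection{Uniqueness}\label{sec:unique}

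Let $\mu$ be an ergodic equilibrium state with positive entropy, and let $\nu$ be as in \S\ref{sec:symbols}. Put $\psi(x)=\int_0^{\tau(x)}\ph(\Phi_tx)\,dt$. Then \eqref{eqn:g} and $P(\ph)=0$ give
\begin{equation}\label{eqn:zero}
\int(\psi-\log g)\,d\nu=0.
\end{equation}

Whenever we speak of $(z,\rho)$-arcs, $z$ is regular, and $\rho$ is so small that Proposition \ref{prop:arcs} applies and that all these arcs are matched with $z$ on $[-1,0]$. A word $w$ of length $n$ \emph{carries} an arc $W$ to the arc $T^nW'$ if $W'$ is a subarc of $W$ contained in $[w]$. Its \emph{weight} is then $\inf_{W'}e^{S_n\psi}$, and its \emph{duration} is $\sup_{W'}S_n\tau$. Proposition \ref{prop:arcs} gives words of bounded duration, and hence of weight bounded below, that carry $(z,\rho)$-arcs to $(z',\rho')$-arcs. We call them \emph{connectors}. A set of words is \emph{prefix-free} if none of its members is a prefix of another.

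\begin{lemma}\label{lem:heavy}
It is impossible that every $(z,\rho)$-arc is carried to $(z,\rho)$-arcs by each word in a finite prefix-free set, depending on the arc, that has total weight at least $2$ and durations bounded independently of the arc.
\end{lemma}
\begin{proof}
Start from one arc and iterate $k$ times. We get subarcs of it with pairwise different itineraries, durations at most $Lk$, and total weight at least $2^k$. Choosing a point in each contradicts Lemma \ref{lem:count}.
\end{proof}

\begin{lemma}\label{lem:returns}
There is a regular point $z$ such that for every small $\rho$ there are $n_0$, $C_0$, and a set $G$ with $\nu(G)>0$ that have the following property. If $x\in G$, $n\ge n_0$, and $T^nx\in G$, then the word $x_0\cdots x_{n-1}$ carries every $(z,\rho)$-arc to a $(z,\rho)$-arc, with weight at least $e^{S_n\psi(x)-C_0}$.
\end{lemma}
\begin{proof}
By \S\ref{sec:symbols} and integrability of $\tau$, there are $\rho_0,K>0$ and a set $F_0$ of positive measure on which $r^s>2\rho_0$, the measure $\nu^u_x$ charges both sides of $x$ beyond $r$-distance $4\rho_0$, and
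\[
\sum_{k\in\ZZ}\tau(T^kx)\Lambda^{-\alpha|k|}\le K.
\]
Let $z$ be a regular point in the support of $\nu|_{F_0}$. Given $\rho\le\rho_0$, apply Proposition \ref{prop:transfer} with
\[
F=F'=F_0\cap B(z,\beta\rho),\quad I=[r(z)-\rho,r(z)+\rho],\quad a=2\rho,\quad b=k_0\rho/10.
\]
Every $(z,\rho)$-arc crosses $W^s(x)$ over $I$ with margin $b$ when $x\in F$, and the image provided by the proposition contains a $(z,\rho)$-arc. If $y$ is matched with $x$ on $[0,n]$, then \eqref{eqn:contract} gives
\[
|S_n\psi(y)-S_n\psi(x)|\le C\sum_{k<n}\tau(T^kx)\Lambda^{-\alpha\min(k,n-k)}\le 2CK.\qedhere
\]
\end{proof}

We may replace $G$ by any subset of positive measure. A point $x$ as in Lemma \ref{lem:returns} is called a \emph{witness} for the word $x_0\cdots x_{n-1}$. The next lemma is the only place where we use that $\mu$ is an equilibrium state.

\begin{lemma}\label{lem:codes}
For almost every unstable leaf $\xi$, with conditional measure $\nu^u_\xi$, the following holds. Given a measurable $E\subset G\cap\xi$ and $N\ge n_0$, there is a finite prefix-free set $\WWW$ of words of length at least $N$, each with a witness $x^w\in E$, such that
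\[
\sum_{w\in\WWW}e^{S_{|w|}\psi(x^w)}\ge\tfrac16\nu^u_\xi(E).
\]
\end{lemma}
\begin{proof}
Consider the words $w$ of length $n\ge N$ that have a witness $x\in E$ with $S_n(\psi-\log g)(x)\ge-1$. By \eqref{eqn:zero} and Atkinson's theorem, their cylinders cover $\nu^u_\xi$-almost all of $E$. Keep those that have no proper prefix of this kind, and then keep finitely many that cover half of the mass of $E$. By \eqref{eqn:g}, each satisfies $e^{S_n\psi(x)}\ge e^{-1}\nu^u_\xi[w]$.
\end{proof}

Taking $E=G\cap\xi$, we obtain for every $N$ a finite prefix-free set of witnessed words of length at least $N$, whose total weight on any $(z,\rho)$-arc is at least a constant $c>0$ independent of $N$. We call it a \emph{code}.

\begin{proposition}\label{prop:unique}
The measure $\mu$ is the only ergodic equilibrium state with positive entropy, and it is weakly mixing.
\end{proposition}
\begin{proof}
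We prove both claims by one argument. For $\omega\ge0$ and a continuous function $f\colon M\to\mathbb C$, put
\[
A_m(x)=\frac1m\sum_{k<m}e^{-i\omega S_k\tau(x)}f(T^kx).
\]
If $x,y$ are matched on $[0,m]$ and $|x-y|\le C\rho$, then \eqref{eqn:contract} and \eqref{eqn:time} give, uniformly as $m\to\infty$,
\begin{equation}\label{eqn:Am}
|A_m(x)-A_m(y)|\le C\omega\rho\|f\|_\infty+o(1).
\end{equation}

\emph{Case A: there is a second such equilibrium state.} Let $\nu'$ be its collision measure, with data $z',\rho',G'$ from Lemma \ref{lem:returns}. Take $\omega=0$, and take $f$ with $\int f\,d\nu=1$ and $\int f\,d\nu'=-1$. Shrink $G$ and $G'$ so that $A_m\to1$ uniformly on $G$, and $A_m\to-1$ uniformly on $G'$.

\emph{Case B: $\mu$ is not weakly mixing.} Then there are $\omega>0$ and a measurable $u\colon M\to S^1$ with $u\circ T=e^{i\omega\tau}u$ almost everywhere. Take $\rho$ so small that all error terms $C\omega\rho$ below are less than $0.01$. Shrink $G$ and multiply $u$ by a constant so that $|u-1|<0.01$ on $G$. Choose $f$ with $|f|\le1$ and $\int|f-u|\,d\nu<0.01$. Since $A_m=u\cdot\frac1mS_m(f\bar u)$, we can shrink $G$ again so that $|A_m-1|<0.03$ on $G$ for all large $m$. Put $(z',\rho',G')=(z,\rho,G)$, and use connectors whose flow time is within $C\rho$ of an odd multiple of $\pi/\omega$.

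In either case, fix $R$. Choose a large $N_1$ and a code $\WWW_1$ for $\nu$ with lengths at least $N_1$. Inductively, choose $N_j$ much larger than the lengths of all connectors and of all words in the earlier codes, and a code $\WWW_j$ with lengths at least $N_j$. Finally, choose a code $\WWW'$ for $G'$ with lengths at least $N_R$. Given a $(z,\rho)$-arc, consider all the words
\[
v\,p\,v'p',\qquad v\in\WWW_1\cup\dots\cup\WWW_R,\quad v'\in\WWW'.
\]
Here $p$ is a connector, chosen once for each $v$, that leads to a $(z',\rho')$-arc, and $p'$ is a connector that leads back to a $(z,\rho)$-arc.

We claim that these words form a prefix-free set. For a fixed index $j$ this holds because $\WWW_j$ and $\WWW'$ are prefix-free. Now let $i<j$, and let $y$ be a point of the arc that follows one of the words. If $v\in\WWW_j$, then comparison with its witness through \eqref{eqn:Am} gives $|A_{N_j}(y)-1|<0.1$. If $v\in\WWW_i$, then with $l=|vp|\ll N_j$,
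\[
A_{N_j}(y)=e^{-i\omega S_l\tau(y)}A_{N_j-l}(T^ly)+o(1),
\]
where the $i$ in the exponent is the imaginary unit. In Case A, the first factor is $1$ and the second is within $0.1$ of $-1$. In Case B, the second factor is within $0.1$ of $1$. The first is within $0.1$ of $-1$: along $v$ the phase changes by $u(x^v)/u(T^{|v|}x^v)$ up to an error $C\omega\rho$, by \eqref{eqn:time}, and along $p$ it changes sign up to such an error. So in both cases $|A_{N_j}(y)+1|<1/2$. By \eqref{eqn:Am}, words with indices $i$ and $j$ differ within their first $N_j$ symbols, which proves the claim.

The total weight of these words is at least $c'R$, where $c'>0$ does not depend on $R$ or on the arc. For large $R$ this contradicts Lemma \ref{lem:heavy}.
\end{proof}

\subsection{Completion of the proof}\label{sec:complete}

By Lemma \ref{lem:usc} and Propositions \ref{prop:positive} and \ref{prop:unique}, it remains to show that $\mu$ has full support and the K property.

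\subsubsection{Full support}

Suppose that $\mu$ vanishes on a nonempty open set $O$. Choose a regular $z'\in M$ whose flight enters $O$. By \eqref{eqn:contract}, for some $m$ the same is true of every point matched with $z'$ on $[-m,m]$. So the word $w^*$ formed by the symbols of $z'$ at the times $|k|<m$ has $\nu[w^*]=0$. After removing a null set from $G$, no witnessed word contains $w^*$.

Take $\rho'$ so small that all $(z',\rho')$-arcs are matched with $z'$ on $[-m,m]$. Connecting from a $(z,\rho)$-arc to a $(z',\rho')$-arc and back, with at least $m$ collisions each way, gives connectors $p$ that contain $w^*$. Choose codes $\WWW_1,\dots,\WWW_R$ as in the last proof, and consider the words $vp$. If $v\in\WWW_i$ and $i<j$, then $vp$ contains $w^*$ and is shorter than every word of $\WWW_j$, and no word of $\WWW_j$ contains $w^*$. So these words form a prefix-free set. Their weight is at least $c'R$, which contradicts Lemma \ref{lem:heavy}.

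\subsubsection{Overlap of futures}

For an unstable leaf $\xi$, let $m_\xi$ be the distribution of the future $(x_k)_{k\ge0}$ under $\nu^u_\xi|_G$. We claim that the pairs $(\xi,\xi')$ for which $m_\xi$ and $m_{\xi'}$ are not mutually singular form a set of positive product measure.

If not, then for every $R$ there are leaves $\xi_1,\dots,\xi_R$ satisfying Lemma \ref{lem:codes} whose measures $m_{\xi_i}$ are pairwise singular and have mass at least $\nu(G)/2$. Choose disjoint compact sets $K_i$ of futures with $m_{\xi_i}(K_i)\ge\nu(G)/4$. For large $N$, futures from different sets $K_i$ differ within their first $N$ symbols. Apply Lemma \ref{lem:codes} to the set of points in $G\cap\xi_i$ with future in $K_i$. The union of the $R$ resulting sets of words is prefix-free and has weight at least $Re^{-C_0}\nu(G)/24$. This contradicts Lemma \ref{lem:heavy}.

\subsubsection{The K property}

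We finish with a version of the Hopf argument. Let $\PPP$ be a finite partition of $\Omega$ such that the $\delta$-neighbourhood of its boundary has $\mu$-measure $O(\delta)$. Balls with typical radii generate arbitrarily fine partitions of this kind. By the Rokhlin--Sinai theorem \cite{Rok67}, the past and future tail $\sigma$-algebras of $\PPP$ under $\Phi_1$ agree modulo null sets, and it suffices to show that they are trivial for all such $\PPP$. Let $E$ be a tail set. For $x\in\Omega$, let $\Theta(x)$ be the function $t\mapsto\one_E(\Phi_tx)$, taken modulo null sets and translations.

By the Borel--Cantelli lemma, almost every point is at distance at least $n^{-2}$ from the boundary of $\PPP$ at time $n$, for all large $|n|$. Typical orbits on a common stable leaf converge exponentially after a shift of time, so they eventually visit the same elements of $\PPP$. The same holds in the past for unstable leaves. Hence there is a set $M_1\subset M$ of full $\nu$-measure such that $\Theta$ is constant on the intersection of $M_1$ with each stable leaf and each unstable leaf.

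By the previous step and Fubini's theorem, there is a leaf $\xi'$ such that $m_\xi$ and $m_{\xi'}$ are not singular for a positive measure set of leaves $\xi$. We may assume that $M_1$ has full conditional measure on $\xi'$ and on each of these $\xi$. Then some point of $\xi\cap M_1$ has the same future as some point of $\xi'\cap M_1$. So $\Theta$ takes the same value on $\xi\cap M_1$ as on $\xi'\cap M_1$, and is therefore constant on a set of positive measure.

Thus the factor of the flow generated by $E$ is carried by a single orbit of the translation flow on $L^1_{\mathrm{loc}}(\RR)$. This orbit has a finite invariant measure, so it is periodic or a fixed point. By weak mixing it is a fixed point, and $\mu(E)\in\{0,1\}$. This proves Theorem \ref{thm:main}.

\section{Proof of Theorem \ref{thm:corridor}}

Rotate the plane so that the corridor is the horizontal strip at heights $0<\zeta<D$, and let $\ell$ be the length of its closed orbits. By maximality, its lower edge is tangent to a scatterer $B^0$ and its upper edge to a scatterer $B^1$.

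\subsection{Hyperbolicity when a whole corridor is maximising}

Subtract a constant so that $P_Z(\ph)=0$, and suppose that the orbits running to the right along the corridor have average $0$. By Corollary \ref{cor:gap}, it suffices to rule out $P(\ph)=0$.

Fix a large $N$ and integers $m_1,\dots,m_k\in[N,2N]$. For $0\le j\le k$, let $B_j$ be the translate of $B^{j\bmod2}$ by $(m_1+\dots+m_j)\ell$ to the right, and let $b_j$ be its point on the edge of the corridor. Take a shortest broken line with vertices $q_j\in B_j$, where $q_0=b_0$ and $q_k=b_k$. We claim that it is a billiard trajectory.

Its unit directions $v_j$ have slopes of alternating sign and of size comparable to $1/N$. By minimality, for $0<j<k$ the vertex $q_j$ lies on $\partial B_j$, and $v_j-v_{j-1}$ is a positive multiple of the outward normal. This is the law of reflection. The normal is perpendicular to $v_j+v_{j-1}$, so it is within $O(1/N)$ of the vertical, and it points into the corridor. Hence $q_j$ is within $O(1/N)$ of $b_j$, and within $O(1/N^2)$ of the corridor. Each segment therefore lies in the corridor except within $O(1/N)$ of its endpoints, and so it meets no other scatterer. This proves the claim.

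Apart from a part of bounded length, each flight consists of $O(N)$ pieces, each within $O(1/N)$ in position and direction of one period of a closed orbit in the corridor. By the hypothesis on the modulus of continuity, the integral of $\ph$ over the flight is $o(\log N)$. We have produced $(N+1)^k$ segments with different itineraries, of length $O(Nk)$, each of weight $e^{-k\,o(\log N)}$. For large $N$ the total weight exceeds $2^k$. By Lemma \ref{lem:count}, $P(\ph)\ne0$, which proves (i).

\subsection{A first order phase transition}

The corridor projects to an open annulus in the torus. Let $f\colon(0,D)\to[0,1]$ be smooth with compact support and mean at most $1/2$, and equal to $1$ only at $D/2$. Put $\ph=f(\zeta)$ over the annulus, and $\ph=0$ elsewhere. Then $P_Z(t\ph)=t$ for $t\ge0$.

An orbit that enters the annulus and is not parallel to it crosses it at constant vertical speed. So every ergodic measure either is carried by a closed orbit in the corridor, or has $\int\ph\,d\mu\le1/2$. Writing $H=P(0)\in(0,\infty)$, we get
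\[
t\le P(t\ph)\le\max(t,\,H+t/2)\quad\text{for }t\ge0.
\]
The function $P(t\ph)-t$ is continuous, and it is nonincreasing because $\ph\le1$. So it is positive on an interval $[0,t_0)$, with $0<t_0\le2H$, and zero on $[t_0,\infty)$.

For $t<t_0$, Corollary \ref{cor:gap} shows that $t\ph$ is hyperbolic, with a unique equilibrium state $\mu_t$, and this measure has $\int\ph\,d\mu_t\le1/2$. For $t>t_0$, an equilibrium state satisfies $t\le t_0+(t-t_0)\int\ph\,d\mu$. Hence $\int\ph\,d\mu=1$, and $\mu$ is carried by the two central orbits of the corridor.

These two orbits also give equilibrium states at $t_0$. By Lemma \ref{lem:usc}, so does any limit $\mu$ of $\mu_t$ as $t\uparrow t_0$. Since $\int\ph\,d\mu\le1/2$, its entropy is at least $t_0/2$, so some of its ergodic components are not carried by $Z$. Finally, the left derivative of $P(t\ph)$ at $t_0$ is at most $1/2$, while the right derivative is $1$. This proves (ii).

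\end{document}
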